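\documentclass[12pt]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{geometry,amssymb,amsthm,amsmath,enumerate}
\usepackage{url}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem*{Claim}{Claim}

\newcommand{\lomegaone}{\ensuremath{\mathcal{L}_{\omega_1,\omega}}}
\newcommand{\LQ}[1]{\ensuremath{\mathcal{L}(Q_{#1})}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bU}{\mathbb{U}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\restrict}{\upharpoonright}
\newcommand{\card}[1]{\left\lvert #1\right\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\Col}{Col}

\title{Incompactness of Cardinality Quantifiers under GCH}
\author{Claude}
\date{Autonomous unpublished manuscript}

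\begin{document}

\begin{abstract}
Let $\LQ{\alpha}$ be first-order logic with the quantifier ``there are at least $\aleph_\alpha$ many''. By theorems from the 1960s, GCH implies that $\LQ{\alpha}$ is countably compact for every $\alpha>0$, except possibly when $\alpha$ is the successor of an ordinal of cofinality $\omega$. The first case left open is $\alpha=\omega+1$.

We show that all the exceptions can occur at once. From a supercompact cardinal we obtain a model of ZFC+GCH in which $\LQ{\alpha}$ is not countably compact for any such $\alpha$. One sentence characterizes the standard model of arithmetic in each of these logics. Consequently their sets of valid sentences are $\Pi^1_1$-hard, and they have no completeness theorem. Large cardinals are necessary for this.

The same model settles the two-cardinal compactness problem under GCH for pairs of uncountable cardinals: compactness holds there exactly in the cases covered by the theorems of Vaught and Shelah. In particular, it fails for $(\aleph_{\omega+1},\aleph_\omega)$.
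\end{abstract}
\maketitle

\section{Introduction}

Whether an $\lomegaone$-sentence has a model of size $\aleph_1$ does not depend on the ambient set theory. The reason is Keisler's completeness theorem for the quantifier ``there are uncountably many'' \cite{Keisler70}, which turns the question into one about proofs. Above $\aleph_1$ this breaks down. Friedman, Hyttinen and Koerwien \cite{FHK} used large cardinals to show that model-existence in $\aleph_\alpha$ is not absolute between models of GCH when $1<\alpha<\omega_1$ and $\alpha\neq\omega$. Milovich and Souldatos \cite{MS} supplied the case $\alpha=\omega$.

These results exclude a completeness theorem that works uniformly in all models of GCH. They leave open whether each model of GCH has completeness and compactness theorems of its own, at least for finitary sentences that prescribe the sizes of definable sets. That is the subject of this paper.

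The logic $\LQ{\alpha}$, introduced by Mostowski \cite{Mostowski}, adds to first-order logic a quantifier $Qx$ meaning ``there are at least $\aleph_\alpha$ many $x$''. It is \emph{countably compact} if every countable, finitely satisfiable set of its sentences has a model. A structure with a distinguished unary predicate $P$ has \emph{type $(\theta,\mu)$} if it has size $\theta$ and $P$ has size $\mu$. The pair $(\theta,\mu)$ is \emph{countably compact} if a countable first-order theory has a model of type $(\theta,\mu)$ whenever each of its finite subsets does. The positive results are classical; see Schmerl's survey \cite{Schmerl}.

\begin{Thm}\label{classical} Assume GCH.
\begin{enumerate}
\item If $\alpha>0$ is not the successor of an ordinal of cofinality $\omega$, then $\LQ{\alpha}$ is countably compact.
\item If $\theta>\mu>\aleph_0$, and either $\cf(\mu)>\omega$ or $\theta\geq\mu^{+\omega}$, then $(\theta,\mu)$ is countably compact.
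\end{enumerate}
\end{Thm}

In part (1), the case $\alpha=1$ is due to Fuhrken and Vaught (see \cite{Keisler70}), and the case of singular $\aleph_\alpha$ to Keisler \cite{Keisler68}. The other cases follow from Fuhrken's ultraproduct argument \cite{Fuhrken}. The two cases of part (2) are due to Shelah \cite{Shelah71} and Vaught \cite{Vaught}, respectively. What remains concerns singular cardinals of countable cofinality. There a positive answer is known from a stronger hypothesis, by Jensen's two-cardinal theorem.

\begin{Thm}[\cite{Jensen}; see \cite{Schmerl}]\label{Jensen} Assume GCH, let $\aleph_\beta$ be singular, and assume $\square_{\aleph_\beta}$. Then $\LQ{\beta+1}$ and $\LQ{1}$ have the same satisfiable countable theories. Hence $\LQ{\beta+1}$ is countably compact and its set of valid sentences is recursively enumerable.
\end{Thm}

The closest negative result is the following theorem of Shelah.

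\begin{Thm}[\cite{Shelah604}]\label{Shelah} It is consistent that $(\aleph_4,\aleph_0)$ is not countably compact, and hence that the logic with all four quantifiers $Q_1,\dots,Q_4$ is not countably compact. It is also consistent that $(\aleph_2,\aleph_0)$ is not countably compact.
\end{Thm}

Theorem \ref{Shelah} does not apply to a single quantifier, or to a pair $(\lambda^+,\lambda)$. Whether some $\LQ{\alpha}$ with $\alpha>0$ can fail to be recursively axiomatizable is recorded as open in \cite[p.~199]{Schmerl}; see also \cite{Kennedy}. We answer the compactness and axiomatizability questions under GCH. Starting from a supercompact cardinal, we produce a model of GCH in which \emph{the converses of both parts of Theorem \ref{classical} hold}. In this model none of the exceptional logics, beginning with $\LQ{\omega+1}$, is recursively axiomatizable (Theorem \ref{compactness}).

It has long been known that $\LQ{\omega+1}$ and $\LQ{1}$ can differ under GCH. Indeed, one sentence describes a special Aronszajn tree, and there may be none on $\aleph_{\omega+1}$ \cite{Shelah79}. This is also the mechanism used at $\aleph_{\omega+1}$ in \cite{FHK}. But the loss of one satisfiable sentence does not harm compactness. For that we need infinitely many requirements that can be met in finite groups and cannot be met together.

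We find them by weakening subadditivity. A subadditive coloring $e\colon[\lambda^+]^2\to\omega$ satisfies two ultrametric inequalities. Replace the maximum in them by a sum. For colorings with values in a nonstandard model of arithmetic this makes little difference, because passing from a number to its order of magnitude turns sums into maxima. For colorings with values in $\omega$ the difference is real: we force a nontrivial coloring of the weak kind while every subadditive coloring remains trivial. A sentence describing a coloring of the weak kind then has models, and in all of them the integers are standard (Theorem \ref{maintheorem}).

Several ingredients come from earlier work. Coherence modulo bounded functions is the behavior of Todor\v cevi\'c's function $\rho_2$ \cite{Todorcevic}. Adding a coherent sequence by initial segments, and analyzing it through a threading forcing and a generic embedding, follows Cummings, Foreman and Magidor \cite{CFM}. For the link between two-cardinal transfer and coherent families of small sets see \cite{Shelah89}, and for subadditive colorings and their failure see \cite{LH,LHR}. The new point in the forcing argument is that any two threads are joined by a finite path of threads in which neighbors differ by at most $1$ everywhere. This is used in Lemma \ref{nobranch}.

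\section{Model-Existence}

In this section we write down the sentence and reduce the problem to two combinatorial statements. Let $\cC$ be the class of singular cardinals of cofinality $\omega$. For each $\lambda\in\cC$ fix an increasing sequence $\langle\lambda_m\mid m<\omega\rangle$ of uncountable regular cardinals with supremum $\lambda$.

\begin{Def}\label{thin} Let $\lambda\in\cC$.
\begin{itemize}
\item For $\omega$-valued functions $f$ and $g$, let $\norm{f-g}\leq\infty$ be the supremum of $\card{f(\xi)-g(\xi)}$ over all $\xi$ at which both are defined.
\item A function $f\colon\beta\to\omega$, where $\beta<\lambda^+$, is \emph{thin} if $\card{\{\xi\mid f(\xi)\leq m\}}\leq\lambda_m$ for all $m<\omega$.
\item A \emph{thin sequence} on $\lambda^+$ is a sequence $\langle f_\beta\mid\beta<\lambda^+\rangle$ of thin functions $f_\beta\colon\beta\to\omega$ such that $\norm{f_\beta-f_\gamma}<\infty$ for all $\beta,\gamma$.
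\item A coloring $e\colon[\lambda^+]^2\to\omega$ is \emph{subadditive} if, for all $\alpha<\beta<\gamma$,
\[e(\alpha,\gamma)\leq\max\{e(\alpha,\beta),e(\beta,\gamma)\}\quad\text{and}\quad e(\alpha,\beta)\leq\max\{e(\alpha,\gamma),e(\beta,\gamma)\}.\]
\item Such a coloring is \emph{trivial} if it is bounded on $[X]^2$ for some unbounded $X\subseteq\lambda^+$.
\end{itemize}
\end{Def}

We will use subadditivity in the following form:
\begin{equation}\label{sub}\tag{$*$}
\text{if $\alpha<\beta<\gamma$ and $e(\beta,\gamma)\leq m$, then}\quad e(\alpha,\beta)\leq m\iff e(\alpha,\gamma)\leq m.
\end{equation}

\begin{Lem}\label{mainlemma}
There is a first-order sentence $\sigma$, whose vocabulary includes unary predicates $P,N$ and the symbols $0,1,+,\cdot,<$, such that the following hold for every $\lambda\in\cC$.
\begin{enumerate}
\item Every model of $\sigma$ has size at most $\card{P}^+$.
\item If there is a thin sequence on $\lambda^+$, then $\sigma$ has a model of type $(\lambda^+,\lambda)$.
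\item Suppose that $\lambda$ is a strong limit and every subadditive coloring of $[\lambda^+]^2$ is trivial. Then in every model of $\sigma$ of type $(\lambda^+,\lambda)$, the structure $(N,0,1,+,\cdot,<)$ is isomorphic to the standard model of arithmetic.
\end{enumerate}
\end{Lem}
\begin{proof}
We use three more binary function symbols $g$, $d$ and $c$. The idea is that $d$ is a distance with values in $N$, and $c(n,\bullet)$ is a coloring that separates any two points at distance at most $n$. Let $\sigma$ assert the following.
\begin{enumerate}[(a)]
\item The universe is linearly ordered by $<$, and for each $x$ the function $g(x,\bullet)$ maps $\{y\mid y<x\}$ injectively into $P$.
\item $N\subseteq P$, and $(N,0,1,+,\cdot,<)$ is the nonnegative part of a discretely ordered commutative ring.
\item If $x<y$, then $d(x,y)\in N$. If $x<y<z$, then
\[d(x,z)\leq d(x,y)+d(y,z)\quad\text{and}\quad d(x,y)\leq d(x,z)+d(y,z).\]
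\item If $n\in N$, then $c(n,x)\in P$.
\item If $x<y$, $n\in N$ and $d(x,y)\leq n$, then $c(n,x)\neq c(n,y)$.
\item If $m\leq n$ are in $N$ and $c(n,x)=c(n,y)$, then $c(m,x)=c(m,y)$.
\end{enumerate}
Part (1) follows from (a).

For part (2), let $\langle f_\beta\mid\beta<\lambda^+\rangle$ be a thin sequence. Take the universe to be $\lambda^+$ with its usual order, let $P=\lambda$ and $N=\omega$ with the usual arithmetic, and choose $g$ as in (a). Put $\bar f_\beta=f_\beta\cup\{(\beta,0)\}$, and for $\alpha<\beta$ let
\[d(\alpha,\beta)=\norm{\bar f_\alpha-\bar f_\beta}<\omega.\]
If $\alpha<\beta<\gamma$, then $\bar f_\alpha$, $\bar f_\beta$ and $\bar f_\gamma$ are all defined on $\alpha+1$, and on this set the last two differ by at most $d(\beta,\gamma)$. This gives (c).

Since $d(\alpha,\beta)\geq f_\beta(\alpha)$, for each $\beta$ and $m$ there are at most $\lambda_m$ ordinals $\alpha<\beta$ with $d(\alpha,\beta)\leq m$. So by recursion on $\beta$ we can choose $c_m(\beta)<\lambda$ different from $c_m(\alpha)$ for all these $\alpha$. Let $c(n,\beta)$ be the image of $\langle c_m(\beta)\mid m\leq n\rangle$ under a fixed injection of $\lambda^{<\omega}$ into $\lambda$. Then (d), (e) and (f) hold. The values of the functions not yet specified are irrelevant.

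For part (3), fix a model of $\sigma$ of type $(\lambda^+,\lambda)$. We first show that $(N,<)$ has cofinality $\omega$. Let $\theta$ be its cofinality, and let $\langle n_i\mid i<\theta\rangle$ be increasing and cofinal. As $\theta\leq\lambda$ is regular, $\theta<\lambda$. Suppose $\theta>\omega$, and write $P=\bigcup_{k<\omega}P_k$ with $\card{P_k}<\lambda$. For each $x$ choose $k$ such that $c(n_i,x)\in P_k$ for $\theta$ many $i$, and let
\[F_x=\{(i,c(n_i,x))\mid i<\theta\text{ and }c(n_i,x)\in P_k\}\subseteq\theta\times P_k.\]
If $x<y$ and $F_x=F_y$, then $c(n_i,x)=c(n_i,y)$ for some $i$ with $n_i\geq d(x,y)$, contrary to (e). So the sets $F_x$ are distinct. But $\lambda$ is a strong limit, so there are at most $\sum_k2^{\theta+\card{P_k}}\leq\lambda$ of them. This contradiction shows that $\theta=\omega$.

By (b), the standard numbers form an initial segment of $N$. Suppose that $N$ has a nonstandard element. Then we may take $n_0$, and hence every $n_k$, to be nonstandard. Let
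\[I_k=\{a\in N\mid a\leq l\cdot n_k\text{ for some standard }l\}.\]
The $I_k$ are increasing initial segments with union $N$. Each $I_k$ is closed under addition and bounded by $n_k\cdot n_k$.

By (a), every set of at most $\lambda$ elements is bounded, so there is an increasing sequence $\langle x_\alpha\mid\alpha<\lambda^+\rangle$. For $\alpha<\beta$ let $e(\alpha,\beta)$ be the least $k$ with $d(x_\alpha,x_\beta)\in I_k$. Since each $I_k$ is closed under addition, (c) shows that $e$ is subadditive. By hypothesis there are $k$ and a set $X$ of size $\lambda^+$ with $e\leq k$ on $[X]^2$. By (e), the map $\alpha\mapsto c(n_k\cdot n_k,x_\alpha)$ is an injection of $X$ into $P$, which is impossible.
\end{proof}

\section{Forcing}

We now add a thin sequence on $\lambda^+$ for all $\lambda\in\cC$, and show that over a suitable ground model all subadditive colorings of $[\lambda^+]^2$ stay trivial. Throughout this section the ground model $W$ satisfies GCH. We assume global choice in $W$ in order to fix the sequences $\langle\lambda_m\mid m<\omega\rangle$; this can be forced without adding sets.

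\begin{Def} Let $\lambda\in\cC$.
\begin{itemize}
\item A condition in $\bS_\lambda$ is a sequence $s=\langle f_\beta\mid\beta\leq\gamma(s)\rangle$, where $\gamma(s)<\lambda^+$, each $f_\beta\colon\beta\to\omega$ is thin, and $\norm{f_\beta-f_{\beta'}}<\infty$ for all $\beta,\beta'\leq\gamma(s)$. The order is end-extension.
\item A \emph{thread} through $s$ is a thin function $t\colon\gamma(s)\to\omega$ with $\norm{t-f_{\gamma(s)}}<\infty$.
\item $\bU_\lambda$ consists of the pairs $(s,t)$ such that $t$ is a thread through $s$. We put $(s',t')\leq(s,t)$ if $s'\supseteq s$ and $t'\supseteq t$.
\item $\bU^k_\lambda$ consists of those $(s,t)\in\bU_\lambda$ for which all values of $t$ are at least $k$. Thus $\bU^0_\lambda=\bU_\lambda$.
\end{itemize}
\end{Def}

Both $\bS_\lambda$ and $\bU_\lambda$ have size $\lambda^+$. Their weakest conditions are those with $\gamma(s)=0$.

\begin{Lem}\label{basic} Let $\lambda\in\cC$ and $k<\omega$.
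\begin{enumerate}
\item If $(s,t)\in\bU_\lambda^k$ and $s'\leq s$, then there is $t'\supseteq t$ with $(s',t')\in\bU_\lambda^k$.
\item If $t$ and $u$ are threads through $s$ and $(s',t')\leq(s,t)$, then $u\cup(t'\setminus t)$ is a thread through $s'$.
\item Every chain $\{(s_i,t_i)\mid i\in I\}$ in $\bU^k_\lambda$ of size at most $\lambda_k$ has a lower bound in $\bU^k_\lambda$. If the chain has no strongest element, then $t=\bigcup_it_i$ is thin, and $\bigl((\bigcup_is_i)^\frown\langle t\rangle,\,t\bigr)$ is a lower bound.
\item For each $\gamma<\lambda^+$, the conditions $s$ with $\gamma(s)\geq\gamma$ are dense in $\bS_\lambda$.
\end{enumerate}
\end{Lem}
\begin{proof}
A function obtained by piecing together two thin functions is thin. For (1), let $t'$ agree with $f_{\gamma(s')}+k$ on $[\gamma(s),\gamma(s'))$. For (2), note that $u\cup(t'\setminus t)$ is at distance $\norm{u-t}<\infty$ from $t'$.

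In (3) we may assume that there is no strongest element. Then the ordinals $\gamma(s_i)$ have no maximum, and their supremum $\gamma$ is below $\lambda^+$. The set $\{\xi\mid t(\xi)\leq m\}$ is empty if $m<k$. If $m\geq k$, it is a union of at most $\lambda_m$ sets of size at most $\lambda_m$. So $t$ is thin. For $\beta<\gamma$ we have $t\restrict\beta\subseteq t_i$ for some $i$, whence $\norm{t-f_\beta}<\infty$.

We prove (4) by induction on $\gamma$. Any $s$ can be lengthened by appending $f_{\gamma(s)}\cup\{(\gamma(s),0)\}$. If $\gamma$ is a limit, choose $k$ with $\lambda_k\geq\cf(\gamma)$. Start with $(s,f_{\gamma(s)}+k)$, and use (1), (3) and the inductive hypothesis to build a descending sequence in $\bU^k_\lambda$ of length $\cf(\gamma)+1$ whose last term reaches $\gamma$.
\end{proof}

\begin{Def}
Let $\bS$ be the Easton-support product of the posets $\bS_\nu$ for $\nu\in\cC$. That is, for every regular $\mu$, a condition is nontrivial at fewer than $\mu$ coordinates below $\mu$. We write $\bS_{<\mu}$, $\bS_{\leq\lambda}$, and so on, for its restrictions. The Easton-support product $\bU_{\leq\lambda}$ is defined in the same way. We write its conditions as pairs $(s,t)$, where $s\in\bS_{\leq\lambda}$ and $t(\nu)$ is a thread through $s(\nu)$ for each $\nu$.
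\end{Def}

By Lemma \ref{basic}(1), the map $(s,t)\mapsto s$ is a projection of $\bU_{\leq\lambda}$ onto $\bS_{\leq\lambda}$. A directed subset of $\bU_{\leq\lambda}$ is a chain in each coordinate. So by Lemma \ref{basic}(3), \emph{every directed subset of $\bU_{\leq\lambda}$ of size at most $\aleph_1$ has a lower bound}.

\begin{Lem}\label{easton}
Forcing with $\bS$ preserves ZFC, cofinalities and GCH. For each $\lambda\in\cC$ it adds a thin sequence on $\lambda^+$, and every subset of $\lambda^+$ in the extension belongs to the extension by $\bS_{\leq\lambda}$.
\end{Lem}
\begin{proof}
For regular $\mu$ we have $\bS\cong\bS_{<\mu}\times\bS_{>\mu}$, and $\card{\bS_{<\mu}}\leq\mu^{<\mu}=\mu$. For $\lambda\in\cC$ above $\mu$, let $k(\lambda)$ be least with $\lambda_{k(\lambda)}\geq\mu$. By Lemma \ref{basic}, the Easton-support product of the posets $\bU_\lambda^{k(\lambda)}$ is closed under descending sequences of length at most $\mu$, and it projects onto $\bS_{>\mu}$. In particular, $\bS_{>\mu}$ is $(\mu+1)$-strategically closed.

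These are the hypotheses of Easton's argument (see \cite[Chapter 15]{Jech}, and \cite[Section 5]{Cummings} for strategic closure). It shows that ZFC is preserved and that every $\mu$-sequence of ordinals in the extension belongs to the extension by $\bS_{<\mu}$. As $\bS_{<\mu}$ is $\mu^+$-c.c., cofinalities are preserved. Counting $\bS_{<\mu}$-names gives $2^\mu=\mu^+$ for regular $\mu$, and then $2^\nu=\nu^{\cf(\nu)}=\nu^+$ for singular $\nu$. The thin sequences come from Lemma \ref{basic}(4), and the last assertion is the case $\mu=\lambda^+$.
\end{proof}

For the next two lemmas fix $\lambda\in\cC$, and put $\bP=\bS_{\leq\lambda}$ and $\bU=\bU_{\leq\lambda}$. Both have size $\lambda^+$. The symbol $\lambda^+$ always denotes the successor of $\lambda$ in $W$, even in extensions that collapse it. We regard $\bP$-names as $\bU$-names by means of the projection. The first lemma says that threads cannot make a subadditive coloring trivial.

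\begin{Lem}\label{nobranch}
Let $\dot e$ be a $\bP$-name for a subadditive coloring of $[\lambda^+]^2$, and suppose that $s^*\in\bP$ forces that $\dot e$ is not trivial. Let $\bC\in W$ be a $\sigma$-closed poset. Then no condition $(s,t,r)\in\bU\times\bC$ with $s\leq s^*$ forces that $\dot e$ is trivial.
\end{Lem}
\begin{proof}
Suppose otherwise. Then there are $n<\omega$, a name $\dot b$, and a condition $p^*\in\bU\times\bC$ whose $\bP$-part extends $s^*$, such that $p^*$ forces that $\dot b$ is unbounded in $\lambda^+$ and $\dot e\leq n$ on $[\dot b]^2$. For $m\geq n$ let $\dot b_m$ name the set
\[\{\alpha<\lambda^+\mid\dot e(\alpha,\beta)\leq m\text{ for some }\beta\in\dot b\text{ above }\alpha\}.\]
By \eqref{sub}, $p^*$ forces:
\begin{enumerate}[(i)]
\item if $\alpha<\beta$ and $\beta\in\dot b$, then $\alpha\in\dot b_m$ if and only if $\dot e(\alpha,\beta)\leq m$;
\item $\dot b\subseteq\dot b_m$, and $\dot e\leq m$ on $[\dot b_m]^2$.
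\end{enumerate}

We need some terminology. Two conditions \emph{disagree} about a statement if one forces it and the other forces its negation. Conditions $(s,t,r)$ and $(s,u,r')$ with the same $\bP$-part are \emph{$m$-close} if
\[t(\nu)=u(\nu)\text{ for all }\nu\in\cC\text{ below }\lambda_m,\qquad\text{and}\qquad\norm{t(\lambda)-u(\lambda)}\leq1.\]
Nothing is required of the other coordinates, or of $r$ and $r'$. When $(s,t,r)$ is extended to $(s',t',r'')$, we can extend $(s,u,r')$ \emph{in parallel} to $(s',u',r')$, where
\[u'(\nu)=u(\nu)\cup(t'(\nu)\setminus t(\nu))\quad\text{for every }\nu.\]
This is a condition by Lemma \ref{basic}(2). If one of several conditions with the same $\bP$-part is extended, and the others are extended in parallel, then the distances between their threads do not change.

\begin{Claim}
For every $m\geq n$ and $p\leq p^*$ there are $\alpha<\lambda^+$ and two $m$-close extensions of $p$ that disagree about $\alpha\in\dot b_m$.
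\end{Claim}

To prove the Claim, write $\bU=\bU^-\times\bU^+$ and $\bP=\bP^-\times\bP^+$, where the first factors consist of the coordinates below $\lambda_m$. Then $\card{\bU^-}\leq\lambda_m$. We first find $\alpha$ and two extensions of $p$ that disagree about $\alpha\in\dot b_m$ and have the same $\bP$-part and the same $\bU^-$-part.

Suppose there are none. Let $U\times C$ be generic and contain $p$. Let $S$, $S^+$ and $U^-$ be the induced generics for $\bP$, $\bP^+$ and $\bU^-$. Let $b'$ be the set of all $\alpha$ for which $\alpha\in\dot b_m$ is forced by some extension of $p$ whose $\bU^-$-part is in $U^-$ and whose $\bP^+$-part is in $S^+$. Clearly $b_m\subseteq b'$. Suppose $\alpha\in b'\setminus b_m$. Take $p^0$ witnessing $\alpha\in b'$, and take $p^1\leq p$ in $U\times C$ forcing $\alpha\notin\dot b_m$. Their $\bU^-$-parts have a common extension in $U^-$, and their $\bP^+$-parts have a common extension in $S^+$. By Lemma \ref{basic}(1), we can extend $p^0$ and $p^1$ to conditions having exactly these parts. This contradicts our supposition. Hence $b_m=b'\in W[S^+][U^-]$.

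Let $\tau\in W[S^+]$ be a $\bU^-$-name for $b_m$, and for $a\in\bU^-$ let $B_a=\{\alpha<\lambda^+\mid a\Vdash\alpha\in\tau\}$, as computed in $W[S^+]$. In that model $\lambda^+$ is regular and larger than $\card{\bU^-}$, so those $B_a$ that are bounded have a common bound. Since $b_m=\bigcup_{a\in U^-}B_a$ is unbounded, some $B_a\subseteq b_m$ is unbounded. By (ii), this set witnesses in $W[S]$ that $e$ is trivial. That is impossible, as $s^*\in S$.

So there are extensions $(s,t^0,r^0)$ and $(s,t^1,r^1)$ of $p$ that disagree about some statement $\alpha\in\dot b_m$ and whose threads agree at all coordinates below $\lambda_m$. Choose an integer $k\geq1$ with $k\geq\norm{t^0(\lambda)-t^1(\lambda)}$. For $l\leq k$ define $w_l$ by moving each value of $t^0(\lambda)$ towards the corresponding value of $t^1(\lambda)$ by $l$ steps, stopping if that value is reached. Thus
\[w_0=t^0(\lambda),\qquad w_k=t^1(\lambda),\qquad\norm{w_l-w_{l+1}}\leq1.\]
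Each $w_l$ lies pointwise between $t^0(\lambda)$ and $t^1(\lambda)$. Therefore it is thin, it is a thread through $s(\lambda)$, and it extends the thread of $p$ at $\lambda$.

For $l<k$ let $p^{(l)}$ be $(s,t^0,r^0)$ with $t^0(\lambda)$ replaced by $w_l$, and let $p^{(k)}=(s,t^1,r^1)$. These conditions extend $p$, and consecutive ones are $m$-close. For $l=1,\dots,k-1$ in turn, extend the $l$-th condition to decide $\alpha\in\dot b_m$, and extend all the others in parallel. At the end all $k+1$ conditions decide $\alpha\in\dot b_m$, consecutive ones are still $m$-close, and the first and last disagree. So two consecutive ones disagree. This proves the Claim.

Next we construct, for $m\geq n$, ordinals $\alpha_m$ and descending sequences of conditions $p_m=(s_m,t_m,r_m)$ and $q_m=(s_m,u_m,r'_m)$, starting from $p_n=q_n=p^*$, such that:
\begin{enumerate}[(a)]
\item $p_{m+1}$ and $q_{m+1}$ disagree about $\alpha_m\in\dot b_m$;
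\item $t_{m+1}(\nu)\setminus t_m(\nu)=u_{m+1}(\nu)\setminus u_m(\nu)$ for all $\nu\in\cC$ below $\lambda_m$;
\item $\norm{t_m(\lambda)-u_m(\lambda)}\leq1$.
\end{enumerate}
Given $p_m$ and $q_m$, apply the Claim to $p_m$ to get $\alpha_m$ and $m$-close extensions $p^0,p^1$. Extend $q_m$ in parallel with the extension of $p_m$ to $p^0$. Extend the result to a condition $q_{m+1}$ deciding $\alpha_m\in\dot b_m$, and extend $p^0$ and $p^1$ in parallel with this last step. One of the two resulting conditions disagrees with $q_{m+1}$. Call it $p_{m+1}$. The parts newly added to the threads of $p_{m+1}$ and $q_{m+1}$ are equal at the coordinates below $\lambda_m$, and they differ by at most $1$ at the coordinate $\lambda$. So (b) and (c) hold.

For each coordinate $\nu$ put $t(\nu)=\bigcup_mt_m(\nu)$ and $u(\nu)=\bigcup_mu_m(\nu)$. Both are thin, by Lemma \ref{basic}(3). Moreover $\norm{t(\nu)-u(\nu)}<\infty$. For $\nu=\lambda$ this follows from (c). For $\nu<\lambda$, choose $m\geq n$ with $\nu<\lambda_m$. By (b), the distance equals $\norm{t_m(\nu)-u_m(\nu)}$, which is finite.

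If $s_m(\nu)$ is eventually constant, let $s(\nu)$ be its eventual value. Otherwise let $s(\nu)=(\bigcup_ms_m(\nu))^\frown\langle t(\nu)\rangle$. In either case, both $t(\nu)$ and $u(\nu)$ are threads through $s(\nu)$. As $\bC$ is $\sigma$-closed, we obtain lower bounds $p=(s,t,r)$ for the $p_m$ and $q=(s,u,r')$ for the $q_m$, \emph{with the same $\bP$-part}.

We now extend $p$ and $q$ finitely many times, keeping their $\bP$-parts equal by extending in parallel. First arrange that $p$ forces $\beta\in\dot b$ for some $\beta>\sup_m\alpha_m$. Then arrange that $q$ forces $\beta'\in\dot b$ for some $\beta'>\beta$. Next let the common $\bP$-part decide $\dot e(\beta,\beta')$, and choose $m\geq n$ at least as large as this value. Finally, let the common $\bP$-part decide $\dot e(\alpha_m,\beta)$ and $\dot e(\alpha_m,\beta')$. By \eqref{sub}, one of these two values is at most $m$ if and only if the other is. By (i), $p$ and $q$ decide $\alpha_m\in\dot b_m$ in the same way. This contradicts (a).
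\end{proof}

The second lemma is a standard generic embedding argument. We use the following absorption fact (see \cite[Section 14]{Cummings}): if $\mathbb Q$ is $\sigma$-closed and $\card{\mathbb Q}\leq\theta=\theta^{\aleph_0}$, then $\mathbb Q\times\Col(\omega_1,\theta)$ is forcing equivalent to $\Col(\omega_1,\theta)$.

\begin{Lem}\label{branch}
Suppose that $V$ satisfies GCH, $\kappa$ is supercompact in $V$, and $W=V[G]$, where $G$ is generic for $\Col(\omega_1,{<}\kappa)$. Let $\dot e\in W$ be a $\bP$-name for a subadditive coloring of $[\lambda^+]^2$. Then there is a $\sigma$-closed $\bC\in W$ such that $\bU\times\bC$ forces that $\dot e$ is trivial.
\end{Lem}
\begin{proof}
In $W$ we have $\kappa=\aleph_2<\lambda$. In $V$ fix an elementary embedding $j\colon V\to M$ with critical point $\kappa$, such that $j(\kappa)>\lambda^+$ and $M$ is closed under $\lambda^+$-sequences. Then $M[G]$ is closed under $\lambda^+$-sequences in $W$. So it contains $\bU$, together with a bijection $\pi\colon\lambda^+\to\bU$. Let $\bC=\Col(\omega_1,[\kappa,j(\kappa)))$. By absorption, $\bU\times\bC$ is forcing equivalent to $\bC$ in $M[G]$.

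Let $U\times C$ be generic for $\bU\times\bC$ over $W$, let $S$ be the induced $\bP$-generic, and put $M^*=M[G][U][C]$. Then $M^*=M[G][H]$ for some $H$ that is $\bC$-generic over $M[G]$. Thus $G\times H$ is generic over $M$ for $j(\Col(\omega_1,{<}\kappa))$, and $j$ extends to an elementary embedding $j\colon W\to M^*$.

The restriction $j\restrict\bU$ belongs to $M^*$, since it can be computed from $\pi$, $j(\pi)$ and $j\restrict\lambda^+$. In $M^*$ the ordinal $\lambda^+$ has size $\aleph_1$. So $j[U]$ is a directed subset of $j(\bU)$ of size at most $\aleph_1$ in $M^*$, and it has a lower bound. Also $\delta=\sup j[\lambda^+]$ is less than $j(\lambda^+)$. Working in $M^*$ and using the closure of $j(\bU)$ again, extend this lower bound in $\omega_1$ steps to a condition $(s',t')$ such that $s'$ decides $j(\dot e)(j(\alpha),\delta)$ for every $\alpha<\lambda^+$. Call the decided value $h(\alpha)$. Then $h\in M^*\subseteq W[U][C]$.

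Let $\alpha<\beta<\lambda^+$. Some $s\in S$ decides $\dot e(\alpha,\beta)$, and $s'\leq j(s)$. Hence $s'$ forces that $j(\dot e)(j(\alpha),j(\beta))$ has the value $e(\alpha,\beta)$. Subadditivity of $j(\dot e)$ at the triple $j(\alpha)<j(\beta)<\delta$ gives
\[e(\alpha,\beta)\leq\max\{h(\alpha),h(\beta)\}.\]
Since $\bU\times\bC$ is $\sigma$-closed, $\lambda^+$ has uncountable cofinality in $W[U][C]$. So $h$ is constant on an unbounded set, and this set witnesses that $e$ is trivial.
\end{proof}

\section{Compactness}

We can now prove the main theorem and draw its consequences. Let $\sigma$ be the sentence from Lemma \ref{mainlemma}.

\begin{Thm}\label{maintheorem}
If the existence of a supercompact cardinal is consistent with ZFC, then so is GCH together with the following statement. For every singular cardinal $\lambda$ of cofinality $\omega$:
\begin{enumerate}
\item $\sigma$ has a model of type $(\lambda^+,\lambda)$;
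\item in every such model, $(N,0,1,+,\cdot,<)$ is isomorphic to the standard model of arithmetic.
\end{enumerate}
\end{Thm}
\begin{proof}
GCH can be forced while preserving a supercompact cardinal, so we may start from $V$ and $W$ as in Lemma \ref{branch}. Then $W$ satisfies GCH. Force with $\bS$ over $W$. By Lemma \ref{easton}, the extension satisfies GCH, has the same cardinals and cofinalities as $W$, and contains a thin sequence on $\lambda^+$ for every $\lambda\in\cC$. So (1) follows from Lemma \ref{mainlemma}(2).

By Lemma \ref{easton} again, any subadditive coloring of $[\lambda^+]^2$ in the extension has an $\bS_{\leq\lambda}$-name $\dot e$. We may assume that every condition forces $\dot e$ to be subadditive. Lemmas \ref{nobranch} and \ref{branch} together show that no condition of $\bS_{\leq\lambda}$ forces $\dot e$ to be nontrivial. So the coloring is trivial, and (2) follows from Lemma \ref{mainlemma}(3).
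\end{proof}

\begin{Rem}
For $\lambda=\aleph_\omega$ alone no class forcing is needed. It suffices that GCH hold and $\kappa$ be $\kappa^{+\omega+1}$-supercompact, and the forcing is $\Col(\omega_1,{<}\kappa)$ followed by $\bS_{\aleph_\omega}$.
\end{Rem}

\begin{Thm}\label{compactness}
The following hold in the model of ZFC+GCH given by Theorem \ref{maintheorem}.
\begin{enumerate}
\item For $\alpha>0$, the logic $\LQ{\alpha}$ is countably compact if and only if $\alpha$ is not the successor of an ordinal of cofinality $\omega$.
\item If $\alpha$ is the successor of an ordinal of cofinality $\omega$, then the set of valid sentences of $\LQ{\alpha}$ is $\Pi^1_1$-hard. In particular, $\LQ{\alpha}$ is not recursively axiomatizable.
\item For $\theta>\mu>\aleph_0$, the pair $(\theta,\mu)$ is countably compact if and only if $\cf(\mu)>\omega$ or $\theta\geq\mu^{+\omega}$.
\end{enumerate}
\end{Thm}
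\begin{proof}
The positive directions of (1) and (3) are Theorem \ref{classical}. Let $\lambda\in\cC$ and $\aleph_\alpha=\lambda^+$. By Lemma \ref{mainlemma}(1), the models of the $\LQ{\alpha}$-sentence
\[\sigma^Q:\qquad\sigma\ \wedge\ Qx\,(x=x)\ \wedge\ \neg Qx\,P(x)\]
are exactly the models of $\sigma$ of type $(\lambda^+,\lambda)$. Let $a$ be a new constant, write $\underline n$ for the $n$-th numeral, and put
\[\Gamma=\{N(a)\}\cup\{\underline n<a\mid n<\omega\}.\]
By Theorem \ref{maintheorem}, every finite subset of $\Gamma\cup\{\sigma^Q\}$ has a model and the whole set has none. This proves (1).

For (2), let $\varphi$ be a sentence of first-order arithmetic with an additional unary predicate $X$, and let $\varphi^N$ be its relativization to $N$. By Theorem \ref{maintheorem}, the sentence $\sigma^Q\to\varphi^N$ is valid if and only if $\varphi$ holds in the standard model for every interpretation of $X$. The set of such $\varphi$ is $\Pi^1_1$-complete.

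For (3), suppose that $\mu\in\cC$ and $\theta=\mu^{+k}$ with $1\leq k<\omega$. Take predicates $P=R_0\subseteq R_1\subseteq\dots\subseteq R_k$, where $R_k$ is the universe. Let $\chi$ say, with new symbols, that each $R_{i+1}$ carries a linear order whose proper initial segments inject into $R_i$. Let it also say that $R_1$ is a model of $\sigma$. In a model of $\chi$ of type $(\theta,\mu)$ we have $\card{R_{i+1}}\leq\card{R_i}^+$ for all $i<k$, and therefore $\card{R_1}=\mu^+$. Conversely, any model of $\sigma$ of type $(\mu^+,\mu)$ occurs as $R_1$ in such a model of $\chi$. So $\Gamma\cup\{\chi\}$ witnesses that $(\theta,\mu)$ is not countably compact.
\end{proof}

Returning to $\lomegaone$, we find that in this model infinite conjunctions add nothing to the model-existence problem at $\aleph_{\omega+1}$.

\begin{Cor}
In the model of Theorem \ref{maintheorem}, for every $\lomegaone$-sentence $\phi$ there is a countable first-order theory $T_\phi$ such that, for every $\lambda\in\cC$, the models of $\phi$ of size $\lambda^+$ are exactly the reducts of the models of $T_\phi$ of type $(\lambda^+,\lambda)$.
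\end{Cor}
\begin{proof}
Assume that $\phi$ and $\sigma$ have disjoint vocabularies, and that $\phi$ is built using $\neg$, $\exists$ and countable conjunctions. Introduce a predicate $R_\psi$ for each subformula $\psi$ of $\phi$, with the obvious axioms for atomic formulas, $\neg$ and $\exists$. For $\psi=\bigwedge_n\psi_n$ introduce a further predicate $R'_\psi$, with the axioms
\[R'_\psi(\underline n,\bar x)\leftrightarrow R_{\psi_n}(\bar x)\quad(n<\omega),\qquad R_\psi(\bar x)\leftrightarrow\forall y\,(N(y)\to R'_\psi(y,\bar x)).\]
Let $T_\phi$ consist of these axioms, $\sigma$ and $R_\phi$. By Theorem \ref{maintheorem}(1), every model of $\phi$ of size $\lambda^+$ expands to a model of $T_\phi$ of type $(\lambda^+,\lambda)$. By Theorem \ref{maintheorem}(2), in a model of $T_\phi$ of that type each $R_\psi$ is equivalent to $\psi$.
\end{proof}

\begin{Cor}
Relative to a supercompact cardinal, neither the countable compactness nor the recursive axiomatizability of $\LQ{\omega+1}$ is absolute between models of ZFC+GCH with the same cardinals and the same subsets of $\aleph_\omega$.
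\end{Cor}
\begin{proof}
Both properties fail in the model of Theorem \ref{maintheorem}. Over that model add a $\square_{\aleph_\omega}$-sequence by initial segments. This forcing has size $\aleph_{\omega+1}$ and is $(\aleph_\omega+1)$-strategically closed \cite{CFM}. So it preserves cardinals and GCH, and adds no subsets of $\aleph_\omega$. By Theorem \ref{Jensen}, both properties hold in the extension.
\end{proof}

Large cardinals cannot be avoided in these results. If GCH holds and $\LQ{\omega+1}$ is not countably compact, or not recursively axiomatizable, then $\square_{\aleph_\omega}$ fails by Theorem \ref{Jensen}. By a theorem of Steel \cite{Steel}, the failure of square at a singular strong limit cardinal implies that the axiom of determinacy holds in $L(\mathbb R)$.

\section{Open Problems}

Our methods do not answer the following questions.
\begin{enumerate}
\item Suppose that $\kappa$ is supercompact and $\lambda>\kappa$ has cofinality $\omega$. Does it follow outright that $(\lambda^+,\lambda)$ is not countably compact?
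\item Under GCH the logic $\LQ{\omega_1+1}$ is countably compact. Must it be recursively axiomatizable?
\item Is $\LQ{\omega}$ countably compact in ZFC? By \cite{Fuhrken} and \cite{Keisler68} the answer is positive when $\aleph_\omega$ is a strong limit, and we do not know what happens when $2^{\aleph_0}>\aleph_\omega$.
\item What is the consistency strength of GCH together with the failure of countable compactness for $\LQ{\omega+1}$? Is it that of GCH together with the failure of $\square_{\aleph_\omega}$?
\item How complicated can the set of valid sentences of $\LQ{\omega+1}$ be under GCH? Can it fail to be constructible?
\end{enumerate}

\begin{thebibliography}{99}

\bibitem{Cummings} J.~Cummings, \emph{Iterated forcing and elementary embeddings}, Handbook of Set Theory, Springer, 2010, 775--883.

\bibitem{CFM} J.~Cummings, M.~Foreman and M.~Magidor, \emph{Squares, scales and stationary reflection}, J. Math. Log. 1 (2001), 35--98.

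\bibitem{FHK} S.-D.~Friedman, T.~Hyttinen and M.~Koerwien, \emph{The nonabsoluteness of model existence in uncountable cardinals for $L_{\omega_1,\omega}$}, Notre Dame J. Form. Log. 54 (2013), 137--151.

\bibitem{Fuhrken} G.~Fuhrken, \emph{Languages with added quantifier ``there exist at least $\aleph_\alpha$''}, The Theory of Models, North-Holland, 1965, 121--131.

\bibitem{Jech} T.~Jech, \emph{Set Theory}, third millennium edition, Springer, 2003.

\bibitem{Jensen} R.~B.~Jensen, \emph{The fine structure of the constructible hierarchy}, Ann. Math. Logic 4 (1972), 229--308.

\bibitem{Keisler68} H.~J.~Keisler, \emph{Models with orderings}, Logic, Methodology and Philosophy of Science III, North-Holland, 1968, 35--62.

\bibitem{Keisler70} H.~J.~Keisler, \emph{Logic with the quantifier ``there exist uncountably many''}, Ann. Math. Logic 1 (1970), 1--93.

\bibitem{Kennedy} J.~Kennedy, \emph{Cardinality quantifiers}, FOM mailing list, 11 January 2022, \url{https://cs.nyu.edu/pipermail/fom/2022-January/023092.html}.

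\bibitem{LH} C.~Lambie-Hanson, \emph{Squares and narrow systems}, J. Symb. Log. 82 (2017), 834--859.

\bibitem{LHR} C.~Lambie-Hanson and A.~Rinot, \emph{Knaster and friends III: Subadditive colorings}, arXiv:2106.10730.

\bibitem{MS} D.~Milovich and I.~Souldatos, \emph{Non-absoluteness of model existence at $\aleph_\omega$}, arXiv:1706.04238.

\bibitem{Mostowski} A.~Mostowski, \emph{On a generalization of quantifiers}, Fund. Math. 44 (1957), 12--36.

\bibitem{Schmerl} J.~H.~Schmerl, \emph{Transfer theorems and their applications to logics}, Chapter V of Model-Theoretic Logics (J.~Barwise and S.~Feferman, eds.), Springer, 1985.

\bibitem{Shelah71} S.~Shelah, \emph{Two cardinal compactness}, Israel J. Math. 9 (1971), 193--198.

\bibitem{Shelah79} S.~Shelah, \emph{On successors of singular cardinals}, Logic Colloquium '78, North-Holland, 1979, 357--380.

\bibitem{Shelah89} S.~Shelah, \emph{``Gap 1'' two-cardinal principles and the omitting types theorem for $\mathcal L(Q)$}, Israel J. Math. 65 (1989), 133--152.

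\bibitem{Shelah604} S.~Shelah, \emph{The pair $(\aleph_n,\aleph_0)$ may fail $\aleph_0$-compactness}, Logic Colloquium '01, Lect. Notes Log. 20, Assoc. Symbol. Logic, 2005, 402--433.

\bibitem{Steel} J.~R.~Steel, \emph{PFA implies $\mathrm{AD}^{L(\mathbb R)}$}, J. Symb. Log. 70 (2005), 1255--1296.

\bibitem{Todorcevic} S.~Todor\v cevi\'c, \emph{Walks on Ordinals and Their Characteristics}, Birkh\"auser, 2007.

\bibitem{Vaught} R.~L.~Vaught, \emph{A L\"owenheim--Skolem theorem for cardinals far apart}, The Theory of Models, North-Holland, 1965, 390--401.

\end{thebibliography}

\end{document}
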